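\documentclass[12pt]{amsart}
\usepackage{amsmath}
\usepackage{amssymb}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Or}{O}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\rk}{rk}

\numberwithin{equation}{section}

\newtheorem{prop}{\bf Proposition}[section]
\newtheorem{thm}[prop]{\bf Theorem}
\newtheorem{cor}[prop]{\bf Corollary}

\begin{document}

\title[Galois realization of spin groups]
{Middle convolution and the inverse Galois problem for spin groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
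We realize the spin group of the form $x_1^2+\dots +x_n^2$ over $\Fp$ as the Galois group of a regular extension of $\Q (t)$ for every $n\geq 7$ and every odd prime $p$.
This solves the inverse Galois problem for the simply connected Chevalley groups of types $B_m$ $(m\geq 3)$ and $D_{2m}$ $(m\geq 2)$ over all prime fields of odd order.
\end{abstract}

\maketitle

\section{Introduction}

Whether every finite group occurs as a Galois group over $\Q$ is a question that goes back to Hilbert.
A finite group $G$ is called regular over $\Q$ if it is the Galois group of an extension of $\Q (t)$ in which $\Q$ is algebraically closed.
By Hilbert's irreducibility theorem, such a group is the Galois group of infinitely many linearly disjoint extensions of any number field.
For groups of a fixed Lie type, most of the known realizations need a congruence condition on the characteristic (see \cite{MM}).

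Let $p$ be an odd prime, and let $\Omega _n(\Fp )$ be the kernel of the spinor norm on the special orthogonal group of $x_1^2+\dots +x_n^2$.
The spin group of this form is a central extension
\begin{equation}
1\longrightarrow \{ \pm 1\} \longrightarrow \Spin _n(\Fp )\longrightarrow \Omega _n(\Fp )\longrightarrow 1 .
\label{eq:spin}
\end{equation}
A Galois extension of a field with group $\Omega _n(\Fp )$ embeds in one with group $\Spin _n(\Fp )$ only if a certain element of the Brauer group of that field vanishes.
The following results are the closest to ours.
For odd $n$, Reiter \cite{Rei} proved that $\Omega _n(\Fp )$ is regular over $\Q$ when $2$ or $3$ is not a quadratic residue modulo $p$.
Zywina \cite{Zyw} proved that the simple quotient of $\Omega _n(\Fp )$ is regular over $\Q$ for all $n\geq 5$ and $p\geq 5$.
He used quadratic twists of elliptic curves, a monodromy theorem of Hall \cite{Hal}, and known cases of the Birch and Swinnerton-Dyer conjecture.
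For the spin groups themselves, Tang \cite{Tan} obtained extensions of $\Q$ by automorphic methods when $n\geq 7$, $n\equiv 0,1,7 \pmod 8$ and $p$ lies in a set of positive density.

Here we prove that {\it $\Spin _n(\Fp )$ is regular over $\Q$ for every $n\geq 7$ and every odd prime $p$} (Theorem \ref{thm:main}), and that the same holds for $\Spin _n(\Z _p)$ (Theorem \ref{thm:padic}).
This covers all spin groups over $\Fp$ in odd dimension $n\geq 7$, and the split ones in dimension $n\geq 8$ divisible by four.
We do not treat forms of even dimension and non-square discriminant, which are covered in \cite{Zyw} only under congruence conditions even for the simple quotient.
Nor do we treat $n\leq 6$.
For $n=3$ the group is $\SL _2(\Fp )$, which has been realized over $\Q$ only for special primes (see \cite{Kar}).

Our starting point is the use that Takemura \cite{Tak} made of the middle convolution.
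He applied the Euler transformation with a half-integral exponent to a rank two system that can be solved on an elliptic curve.
The resulting Heun equation is not rigid, but its monodromy can still be calculated, because the transformation carries over what is known about the original system.
We apply the transformation
\begin{equation}
y(x)\longmapsto \int y(x)(z-x)^{-1/2}dx
\label{eq:Euler}
\end{equation}
modulo $p$, and we let it carry arithmetic information as well.
The solvable object is now a rational elliptic surface all of whose divisor classes are defined over $\Q$.
Its quadratic twists give orthogonal Galois representations in every dimension $n\geq 7$, and their monodromy is calculated from Eq.(\ref{eq:Euler}).
The middle convolution is due to Katz \cite{Kat}, and it was brought into inverse Galois theory by Dettweiler-Reiter \cite{DR1} and V\"olklein \cite{Vol}.
For realizations of groups of type $A$, see \cite{Det,DR3,Nes}.

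Three obstructions separate an orthogonal representation from the spin group: the determinant, the spinor norm and the Brauer class.
We construct a smooth projective rational variety of twists on which every inertia group acts with odd order, so that all three are constant.
This device is modelled on Mestre's realization of the double covers of the alternating groups (\cite{Mes}, see also \cite{Ser}).
We then let the twisting polynomial tend to a square.
In this limit the representation is built from a trivial one and a hyperbolic one, and the three constants are seen to vanish together.

The sections are arranged in the following way.
Section \ref{sec:spin} fixes notation and gives two criteria for orthogonal groups.
In section \ref{sec:MC}, we recall the middle convolution and determine its monodromy group for a class of rank two systems.
In section \ref{sec:RES}, we construct the rational elliptic surfaces.
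In section \ref{sec:twist}, we calculate the monodromy and a degeneration of their quadratic twists.
The main theorem is proved in section \ref{sec:main}, and its $p$-adic form in section \ref{sec:padic}.

\section{Orthogonal groups and spin groups} \label{sec:spin}

Throughout the paper $p$ is an odd prime and $k=\Fp$.
We write $G_K$ for the absolute Galois group of a field $K$, and $\chi$ for the cyclotomic character modulo $p$.

Let $F$ be a $k$-vector space of dimension at least five with a non-degenerate symmetric form $\langle \, ,\, \rangle$.
Its discriminant is the determinant of a Gram matrix modulo squares.
Let $\Omega (F)$ be the kernel of the spinor norm on $\SO (F)$, and let $\Spin (F)$ be the group of $k$-points of the spin group.
Then $\Spin (F)$ is a perfect group and a central double cover of $\Omega (F)$.
These groups do not change when the form is multiplied by a scalar.
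Hence $\Spin (F)\simeq \Spin _n(\Fp )$, $n=\dim F$, if $n$ is odd or the discriminant is a square.

\begin{prop} \label{prop:lift}
Let $\rho :G\to \Or (F)$ be a continuous representation of a profinite group which preserves a totally isotropic subspace $L\neq 0$.
Assume that $G$ acts trivially on $L^{\perp }/L$, and that $\det (\rho |_L)=\eta ^2$ for a continuous character $\eta :G\to k^{\times }$.
Then $\rho$ takes values in $\Omega (F)$ and lifts to $\Spin (F)$.
\end{prop}
\begin{proof}
Let $P$ be the algebraic group of isometries that preserve $L$ and act trivially on $L^{\perp }/L$.
It is the semidirect product of a connected unipotent group and $\GL (L)$.
Set
\[
\tilde{P}=\{ (g,\lambda )\in P\times \mathbb{G}_m \mid \det (g|_L)=\lambda ^2\} .
\]
A cocharacter of $\GL (L)$ lifts to the spin group if and only if the sum of its weights on $L$ is even, and the condition for lifting to $\tilde{P}$ is the same.
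A central double cover of $P$ is determined by the cocharacters that lift to it.
Hence the inverse image of $P$ in the spin group is isomorphic to $\tilde{P}$ over $P$.
The isomorphism is unique because $\tilde{P}$ is connected, so it is defined over $k$.
The pair $(\rho ,\eta )$ is the required lift.
\end{proof}

For an isotropic vector $u\neq 0$ and $y\in u^{\perp }$, the Eichler transformation is defined by
\begin{equation}
\tau (u,y)w=w+\langle w,u\rangle y-\langle w,y\rangle u-\tfrac{1}{2}\langle y,y\rangle \langle w,u\rangle u .
\end{equation}
It is additive in $y$, and it satisfies $\tau (u,u)=1$, $\tau (cu,y)=\tau (u,cy)$ and $g\tau (u,y)g^{-1}=\tau (gu,gy)$ for $g\in \Or (F)$.
If $u,v$ are isotropic and $\langle u,v\rangle \neq 0$, then the groups $\tau (u,u^{\perp })$ and $\tau (v,v^{\perp })$ generate $\Omega (F)$ (see \cite[Chapter 11]{Tay}).
For a subgroup $H\subset \Or (F)$ we set
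\begin{equation}
N_u=\{ y\in u^{\perp }\mid \tau (u,y)\in H\} .
\label{eq:Nu}
\end{equation}
Since $k$ is a prime field, $N_u$ is a subspace. It is stable under the elements of $H$ that fix $u$.
Eichler transformations are used in a similar way for vanishing lattices in \cite{Ebe}.

\begin{prop} \label{prop:gen}
Let $H\subset \Or (F)$ be an irreducible subgroup generated by elements $g$ with $\rk (g-1)\leq 2$.
If $H$ contains $\Omega (F')$ for a non-degenerate subspace $F'$ of dimension five, then $H$ contains $\Omega (F)$.
\end{prop}
\begin{proof}
For an isotropic vector $0\neq u\in F'$ we have $N_u=(F'\cap u^{\perp })\oplus Z$ with $Z\subset F'^{\perp }$.
The space $Z$ does not depend on $u$, because $\Omega (F')$ is transitive on these vectors and acts trivially on $F'^{\perp }$.
It suffices to show that $F'\oplus Z$ is stable under $H$.
Indeed, irreducibility then gives $N_u=u^{\perp }$ for all such $u$.

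Let $g$ be one of the generators, and let $M$ be the space of vectors of $F'$ fixed by $g$.
Since $\dim M\geq 3$, there is an isotropic vector $0\neq u\in M$, and $gN_u=N_u$.
If $M$ contains an isotropic vector $u'\notin ku$, then $F'\oplus Z=N_u+N_{u'}$ is stable under $g$.

Otherwise $M$ is the orthogonal sum of $ku$ and an anisotropic plane $M'$.
Choose an isotropic vector $v\in F'\cap M'^{\perp }$ with $\langle u,v\rangle =1$, and set $y=gv-v\in u^{\perp }$.
Since $gv$ is isotropic, we have $gv=\tau (u,y)v$.
Let $\sigma$ act as $-1$ on $ku+kv$ and as $1$ on the orthogonal complement.
The spinor norm is surjective on $\SO (M')$, so $\sigma \sigma '\in \Omega (F')$ for some $\sigma '\in \SO (M')$.
The element $g$ commutes with $\sigma '$, and $g\sigma g^{-1}=\tau (u,y)\sigma \tau (u,-y)$.
Therefore $H$ contains
\[
g(\sigma \sigma ')g^{-1}(\sigma \sigma ')^{-1}=\tau (u,y)\, \sigma \tau (u,-y)\sigma =\tau (u,2y).
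\]
Thus $y\in N_u$, and $F'\oplus Z=N_u+kv$ is again stable under $g$.
\end{proof}

\section{Middle convolution} \label{sec:MC}

Let $\cV$ be a local system of $k$-vector spaces of rank two on $\C \setminus \{ t_1,\dots ,t_m\}$ with fibre $V$.
We assume that its monodromy is an irreducible subgroup of $\SL (V)$.
For a polynomial $f(x)$, let $\cK _f$ be the rank one system defined by $\sqrt{f}$.
The letter $j$ always denotes the inclusion into $\PP ^1$ of an open set on which the sheaf in question is locally constant.
The middle convolution of $\cV$ with the parameter $-1$ is the local system in the variable $z$ with fibres
\begin{equation}
F=H^1(\PP ^1,j_*(\cV \otimes \cK _{z-x})).
\label{eq:MC}
\end{equation}
It is the cohomological form of Eq.(\ref{eq:Euler}).
By Poincar\'e duality, the alternating form on $V$ gives a non-degenerate symmetric form on $F$ which is invariant under the monodromy.

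Choose a base point far from $t_1,\dots ,t_m,z$, and standard loops $\alpha _1,\dots ,\alpha _m,\alpha _z$ around these points whose product is a loop around infinity.
Let $A_i$ be the monodromy of $\cV$ along $\alpha _i$, and set $V_i=(A_i-1)V$.
The loop $\alpha _z$ acts on $\cV \otimes \cK _{z-x}$ as $-1$.
Hence every cohomology class is represented by a unique crossed homomorphism $\xi$, $\xi (\alpha \beta )=\xi (\alpha )+\alpha \xi (\beta )$, such that $\xi (\alpha _z)=0$.
The space $F$ consists of the classes that are trivial around each puncture.
With $u_i=\xi (\alpha _i)$, we obtain
\begin{equation}
F=\Big\{ (u_1,\dots ,u_m)\in \bigoplus _iV_i \ \Big| \ \sum _iA_1\cdots A_{i-1}u_i\in (A_1\cdots A_m+1)V\Big\} .
\label{eq:F}
\end{equation}
For $v\in V_l$ we define the vector $e_l(v)$ by
\begin{equation}
e_l(v)_i=\begin{cases} (A_i-1)v & (i<l),\\ -(A_l+1)v & (i=l),\\ -(A_i-1)v & (i>l).\end{cases}
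\label{eq:e}
\end{equation}
For this vector the sum in Eq.(\ref{eq:F}) equals $-(A_1\cdots A_m+1)v$, so $e_l(v)\in F$.
The map $e_l:V_l\to F$ is injective, since a non-zero vector in its kernel would span an invariant line.

The next statement is the formula of Dettweiler and Reiter in these coordinates.
We include the calculation, which uses only that $2$ is invertible in the coefficient ring.

\begin{prop} $($cf.\ \cite{DR2}$)$ \label{prop:DR}
The monodromy group of the middle convolution is generated by the maps
\begin{equation}
T_l(u)=u+e_l(u_l)\qquad (l=1,\dots ,m),
\label{eq:T}
\end{equation}
where $T_l$ corresponds to a simple loop of $z$ around $t_l$.
Moreover $T_le_l(v)=e_l(-A_lv)$.
\end{prop}
\begin{proof}
Set $\gamma =\alpha _l\alpha _z\alpha _l^{-1}\alpha _z^{-1}$.
A suitably oriented simple loop of $z$ around $t_l$ fixes $\alpha _i$ for $i<l$, and acts on the other generators by Artin's formulae
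\[
\alpha _l\mapsto \alpha _l\gamma ^{-1},\qquad \alpha _i\mapsto \gamma \alpha _i\gamma ^{-1}\quad (l<i\leq m),\qquad \alpha _z\mapsto \gamma \alpha _z .
\]
The element $\gamma$ acts trivially on $V$, and $\xi (\gamma )=2u_l$.
The transformed crossed homomorphism therefore takes the values
\[
u_i\ \ (i<l),\qquad u_l-2A_lu_l,\qquad u_i-2(A_i-1)u_l\ \ (i>l),\qquad 2u_l
\]
on the generators.
Adding the coboundary $\alpha \mapsto (\alpha -1)u_l$ makes the last value zero and gives Eq.(\ref{eq:T}).
The final assertion follows from Eq.(\ref{eq:e}).
\end{proof}

For $p\geq 5$, results of the following kind were proved by Hall \cite{Hal} from the classification of reflection groups.
We give a direct proof that includes $p=3$.

\begin{prop} \label{prop:big}
Assume that $A_1=A_2=-1$ and that $A_3$ is unipotent and different from $1$.
Then the group $H$ generated by $T_1,\dots ,T_m$ contains $\Omega (F)$.
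\end{prop}
\begin{proof}
We first show that $H$ is irreducible.
Let $Z\neq 0$ be an invariant subspace, and set $Z_l=e_l^{-1}(Z)\subset V_l$.
By Eq.(\ref{eq:T}), $Z_l$ contains the $l$-th coordinate of every element of $Z$.
Hence $\sum _lZ_l\neq 0$, and Eq.(\ref{eq:e}) gives $(A_i-1)Z_l\subset Z_i$ for all $i,l$.
Thus $\sum _lZ_l$ is an invariant subspace of $V$, so it equals $V$, and $Z_i=V_i$ for all $i$.
It follows that $Z$ contains $\sum _i(T_i-1)F$, which is the orthogonal complement of the fixed space of $H$.
The fixed space is zero because the maps $e_i$ are injective. Therefore $Z=F$.

Since $\rk (T_l-1)\leq 2$, by Proposition \ref{prop:gen} it remains to find the subspace $F'$.
The first two coordinates of $e_l(v)$ are
\begin{equation}
(0,2v)\ \ (l=1),\qquad (-2v,0)\ \ (l=2),\qquad (-2v,-2v)\ \ (l\geq 3).
\label{eq:two}
\end{equation}
Set $W=e_1(V)+e_2(V)=(T_1-1)F+(T_2-1)F$.
Then $W^{\perp }=\{ u\mid u_1=u_2=0\}$, and Eq.(\ref{eq:two}) shows that $W$ is non-degenerate of dimension four.
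We identify $W$ with $k^2\otimes V$ by $e_i(v)=\epsilon _i\otimes v$, where $\epsilon _1,\epsilon _2$ is the standard basis.
We have
\[
T_1e_2(v)=e_2(v)-2e_1(v),\qquad T_2e_1(v)=e_1(v)+2e_2(v).
\]
Hence $T_1$ and $T_2$ generate $\SL _2(k)\otimes 1$, acting trivially on $W^{\perp }$.
The form on $W$ is symmetric and invariant under this group, so it is the tensor product of two alternating forms.
Consequently, if $h,h'$ is a basis of $k^2$ and $v,v'$ is a basis of $V$, then $\tau (h'\otimes v,h'\otimes v')$ is a non-trivial unipotent element of $\SL _2(k)\otimes 1$, and $\tau (h'\otimes v,h\otimes v)$ is a non-trivial unipotent element of $1\otimes \SL (V)$ that fixes $v$.

Write $V_3=kv$. Then $T_3$ is the reflection in $a=e_3(v)$.
By irreducibility there is an index $l>3$ with $A_lv\notin kv$.
The group $H$ also contains the reflection in $a'=T_la=a-e_l((A_l-1)v)$.
Set $h=\epsilon _2-\epsilon _1$ and $v'=v-(A_l-1)v$.
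Then $v,v'$ is a basis of $V$, and Eq.(\ref{eq:two}) gives
\[
a=h\otimes v+b,\qquad a'=h\otimes v'+b',\qquad b,b'\in W^{\perp }.
\]
Since $\langle b,b\rangle =\langle a,a\rangle \neq 0$, the space $F'=W\oplus kb$ is non-degenerate.

Take $h'\notin kh$ and set $u=h'\otimes v$.
The space $N_u$ of Eq.(\ref{eq:Nu}) contains $h'\otimes v'$.
The vector $a$ is orthogonal to $u$ but not to $h'\otimes v'$, so by applying $T_3$ we find $a\in N_u$.
Conjugating $\tau (u,a)$ by $-1\in \SL _2(k)$ gives $h\otimes v-b\in N_u$.
Hence $h\otimes v$ and $b$ lie in $N_u$, and $N_u\supset F'\cap u^{\perp }$.
The same argument for $a'$ gives $\tau (h'\otimes v',h\otimes v')\in H$.
This element and $\tau (u,h\otimes v)$ generate $1\otimes \SL (V)$.
Now $\SL _2(k)\otimes \SL (V)\subset H$ preserves $F'$ and moves $u$ to $h\otimes v'$, which is not orthogonal to $u$.
Therefore $H\supset \Omega (F')$.
\end{proof}

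\section{Rational elliptic surfaces} \label{sec:RES}

We construct the rank two systems to which the convolution will be applied.
For Kodaira's classification of singular fibres and its relation to root lattices, we refer to \cite{SS}.
Prescribing the reducible fibres by means of points on a singular cubic is a classical method (see \cite{Loo,SS}).

\begin{prop} \label{prop:surface}
For $r=0,\dots ,6$ there is a relatively minimal rational elliptic surface $\pi :X\to \PP ^1$ with a section, defined over $\Q$, such that $G_{\Q }$ acts trivially on $\Pic (X_{\overline{\Q }})$ and the fibres are as follows.
\[
\begin{array}{c|ccccccc}
r & 0&1&2&3&4&5&6\\ \hline
\text{reducible fibres} & \mathrm{II}^* & \mathrm{I}_8 & \mathrm{I}_2^* & \mathrm{I}_1^* & \mathrm{I}_0^* & \mathrm{I}_4 & \mathrm{I}_2,\mathrm{I}_2\\
\text{their root lattice } R & \mathsf{E}_8 & \mathsf{A}_7 & \mathsf{D}_6 & \mathsf{D}_5 & \mathsf{D}_4 & \mathsf{A}_3 & 2\mathsf{A}_1\\
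|\det R| & 1&8&4&4&4&4&4\\
\text{fibre at } x=0 & \mathrm{I}_1 & \mathrm{I}_1 & \mathrm{I}_1 & \mathrm{I}_1 & \mathrm{I}_1 & \mathrm{II} & \mathrm{II}
\end{array}
\]
The fibre at $x=\infty$ is smooth, and for $r\leq 4$ the fibre at $x=0$ is split.
\end{prop}
\begin{proof}
Let $\Gamma$ be a plane cubic over $\Q$ with a rational flex, having a node with rational tangents if $r\leq 4$ and a cusp if $r\geq 5$.
With the flex as origin, its smooth rational points form a group isomorphic to $\Q ^{\times }$ or $\Q$.
Fix a point $P$ of infinite order in this group and integers $a_1,\dots ,a_9$ with sum zero.
Let $X$ be obtained by blowing up successively the points $a_iP$ on the strict transform of $\Gamma$.
Then $\Pic (X_{\overline{\Q }})$ has the basis $E_0,E_1,\dots ,E_9$ formed by the class of a line and the exceptional classes, all of which are defined over $\Q$.
The curve $\Gamma \subset X$ is anticanonical and has trivial normal bundle.
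Since $H^1(X,\mathcal{O})=0$, it moves in a pencil without base points.
This pencil is a relatively minimal elliptic fibration, and the last exceptional curve is a section.
We choose the coordinate on the base so that $\Gamma$ lies over $0$ and a smooth fibre lies over $\infty$.

The lattice $\Lambda =K_X^{\perp }/\Z K_X$ is negative definite of type $\mathsf{E}_8$.
A class $\alpha =\sum _{i=0}^9m_iE_i\in K_X^{\perp }$ is trivial on $\Gamma$ if and only if $\varphi (\alpha )=\sum _{i=1}^9m_ia_i$ vanishes.
Every component of a reducible fibre is thus a root in the kernel of $\varphi$.
Conversely, let $\alpha ^2=-2$ and $\varphi (\alpha )=0$, and consider
\[
0\to \mathcal{O}(\alpha +K_X)\to \mathcal{O}(\alpha )\to \mathcal{O}_{\Gamma }\to 0 .
\]
If $\alpha$ is not effective, then $\mathcal{O}(\alpha +K_X)$ has $H^0=0$ and $H^1\neq 0$.
Its Euler characteristic is zero, so $H^2\neq 0$, and $-\alpha$ is effective by Serre duality.
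In either case $\alpha$ is a combination of components of fibres.
Hence $R\subset \Lambda$ is generated by the roots in the kernel of $\varphi$.

Every linear form on $\Lambda$ has a non-zero multiple that arises as $\varphi$ from some $(a_i)$.
Each lattice in the table belongs to a subdiagram of $\mathsf{E}_8$.
It is obtained from a form that vanishes on the simple roots of this subdiagram and is positive on the others.
For $r\leq 5$ the lattice determines the type of the reducible fibre.

For $r=6$ we must also exclude the type III.
Take $\Gamma :v=u^3$ and $P=(1,1)$, so that $a_iP=(a_i,a_i^3)$, and impose
\begin{equation}
a_1+\dots +a_9=a_1+a_2+a_3=a_1+a_4+a_5=0 .
\label{eq:lin}
\end{equation}
For a general solution the nine points are distinct and $R=2\mathsf{A}_1$.
Write $\prod _{i\leq 3}(u-a_i)=u^3-b_1u-b_0$ and $\prod _{i\geq 4}(u-a_i)=u^6+\sum _{i\leq 4}c_iu^i$.
One reducible fibre consists of the line $v=b_1u+b_0$ and the conic
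\[
v^2+c_4uv+c_3v+c_2u^2+c_1u+c_0=0 .
\]
It is of type $\mathrm{I}_2$ if the restriction of this equation to the line has non-zero discriminant.
The discriminant is a polynomial in $(a_i)$, and at the solution $(0,0,0,1,-1,0,1,1,-2)$ of Eq.(\ref{eq:lin}) it equals $c_1^2-4c_0c_2=4$.
By symmetry the discriminant for the other fibre is not identically zero either.
A general integral solution of Eq.(\ref{eq:lin}) therefore has the required properties.
\end{proof}

The irreducible singular fibres are of type $\mathrm{I}_1$ or II, and the Euler numbers of the fibres add up to $12$.
Hence the number $\mu$ of multiplicative fibres satisfies
\begin{equation}
1\leq \mu \leq 8, \qquad \text{and}\qquad \mu =2 \ \text{ if } r=0 .
\label{eq:mu}
\end{equation}
From now on, $\cV$ denotes the \'etale local system formed by the $p$-torsion points of the smooth fibres, and $\cG =j_*\cV$.
The Weil pairing gives $\det \cV =k(1)$.
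Cohomology is always taken over an algebraic closure.

The local monodromy $A$ of $\cV$ is given by Kodaira's table.
At a multiplicative fibre $\mathrm{I}_b$ it is unipotent, and $A\neq 1$ because $b$ divides $8$.
At a fibre $\mathrm{I}_b^*$ the matrix $-A$ is unipotent, and at a fibre II or $\mathrm{II}^*$ it has order three.
At all these additive fibres $\det (A-1)$ is $4$ or $1$, so $A-1$ is invertible.

\begin{prop} \label{prop:seed}
The geometric monodromy of $\cV$ is irreducible.
The space $H^1(\PP ^1,\cG )$ has dimension $r$, and $G_{\Q }$ acts trivially on it.
If $r$ is even, then its discriminant is a square.
\end{prop}
\begin{proof}
The modular invariant of the fibres is non-constant, and the order of each of its poles divides $8$.
If $\cV$ had an invariant line, then this function would factor through the modular curve $X_0(p)$.
That curve has a cusp of width $p$, which is a contradiction.

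The natural injection $R^1\pi _*k(1)\to \cG$ is bijective, since both stalks have dimension one at a multiplicative fibre and zero at an additive one.
We have $H^2(X,k(1))=\Pic (X_{\overline{\Q }})\otimes k$.
The Leray spectral sequence identifies $H^1(\PP ^1,\cG )$ with the space of classes orthogonal to all components of fibres, modulo the class of a fibre.
This identification respects the Galois action and, up to sign, the forms.
Thus $H^1(\PP ^1,\cG )$ is the orthogonal complement of $R\otimes k$ in $\Lambda \otimes k$.
The assertions follow from the table, because $\Lambda$ is unimodular and $p\nmid \det R$.
\end{proof}

\section{Monodromy of quadratic twists} \label{sec:twist}

Every integer $n\geq 7$ can be written as
\begin{equation}
n=r+2d-\nu ,\qquad d\in 4\Z _{>0},\quad 0\leq r\leq 6,\quad \nu \in \{ 0,1\} ,
\label{eq:n}
\end{equation}
where $\nu =1$ occurs only with $r=0$.
We fix such an expression, together with the surface of Proposition \ref{prop:surface} for this value of $r$.
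Let $D\subset \overline{\Q }$ be the set of points with singular fibre.

Let $B$ be the affine space over $\Q$ of polynomials $f=x^{\nu }\tilde{f}(x)$ of degree at most $d$.
We regard $f$ and $\tilde{f}$ as binary forms of degrees $d$ and $d-\nu$.
Let $B^{\circ }\subset B$ be the complement of the discriminant of $\tilde{f}$ and of the hyperplanes $\tilde{f}(t)=0$ $(t\in D)$.
Let $q:C_f\to \PP ^1$ be the double cover $y^2=f(x)$.
For $f\in B^{\circ }$ we set
\begin{equation}
F_f=H^1(\PP ^1,j_*(\cV \otimes \cK _f))=H^1(C_f,q^*\cG )^- ,
\end{equation}
where the minus sign denotes the part on which $y\mapsto -y$ acts as $-1$.
The two expressions agree because $\cV \otimes \cK _f$ has no local invariants at the roots of $f$.

In the Euler-Poincar\'e formula, a root of $f$ outside $D$ increases the dimension by two, and the root $x=0$ in the case $\nu =1$ increases it by one.
The groups $H^0$ and $H^2$ vanish by irreducibility, so Proposition \ref{prop:seed} gives $\dim F_f=n$.
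The singular points of $\cV \otimes \cK _f$ form a divisor that is \'etale over $B^{\circ }$, and hence the spaces $F_f$ form an \'etale local system on $B^{\circ }$.
The cup product takes values in $H^2(C_f,k(1))=k$.
We obtain a representation of the arithmetic fundamental group
\begin{equation}
\pi _1(B^{\circ })\longrightarrow \Or (F),\qquad \dim F=n .
\label{eq:rho}
\end{equation}

We shall use the following facts on vanishing cycles \cite[Expos\'es XIII, XV]{SGA}.
Consider a proper flat family of curves over $K[[\varepsilon ]]$, where $K$ has characteristic zero, with smooth generic fibre $C$ and nodal special fibre $C_0$. Let $\mathcal{S}$ be a constructible sheaf of $k$-vector spaces on the family.
There are no vanishing cycles at a smooth point of $C_0$ if, near that point, $\mathcal{S}$ is locally constant on a divisor \'etale over the base and on its complement.
Near a node $P$, suppose that $\mathcal{S}$ is locally constant.
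Then the vanishing cycles form a space $\Phi _P$ placed in degree one, on which the inertia group acts trivially, and $\Phi _P\simeq \mathcal{S}_P(-1)$ if the node and its two branches are defined over $K$.
When all vanishing cycles lie at the nodes and in degree one, there is an exact sequence of Galois modules
\begin{equation}
0\to H^1(C_0,\mathcal{S})\to H^1(C,\mathcal{S})\to \bigoplus _P\Phi _P .
\label{eq:van}
\end{equation}

\begin{prop} \label{prop:monod}
(i) The geometric monodromy group of Eq.(\ref{eq:rho}) contains $\Omega (F)$.\\
(ii) Let $t\in D$ have a multiplicative fibre, and let $t\neq 0$ if $\nu =1$. Then the monodromy around the hyperplane $\tilde{f}(t)=0$ has order two.
The monodromy around every other component of $B\setminus B^{\circ }$ has odd order.
\end{prop}
\begin{proof}
Take a general $f_1\in B(\C )$ of degree $d-1$, and consider the line $f=(z-x)f_1(x)$ with the parameter $z$.
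On this line our local system is the middle convolution of $\cV \otimes \cK _{f_1}$.
The polynomial $f_1$ has $d-1-\nu \geq 2$ roots outside $D$, and at these roots the monodromy of $\cV \otimes \cK _{f_1}$ is $-1$.
By Eq.(\ref{eq:mu}) there is a multiplicative fibre at which $f_1$ does not vanish.
The standard loops can be chosen for any ordering of the singular points, so (i) follows from Proposition \ref{prop:big}.

At $z=t\in D$ the line meets the hyperplane $\tilde{f}(t)=0$ transversally, and it meets no other component there.
Let $A$ be the monodromy of $\cV \otimes \cK _{f_1}$ at $t$.
By Proposition \ref{prop:DR}, the monodromy $T$ around the hyperplane acts as $-A$ on a subspace isomorphic to $(A-1)V$, and trivially on the quotient.
For the points $t$ in the first assertion of (ii), $A$ is a non-trivial unipotent matrix and $T$ is a reflection.
For the other points of $D$, including $t=0$ when $\nu =1$, the order of $-A$ is odd.
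The order of $T$ differs from it by a power of $p$, so it is odd as well.

Finally, at a general point of the discriminant the curve $C_f$ acquires one node, which lies over a point outside $D$.
The inertia group acts trivially on the two outer terms of Eq.(\ref{eq:van}).
Hence the monodromy is unipotent, and its order is a power of $p$.
\end{proof}

We now let $f$ tend to a square.
Fix $g\in \Q [x]$ of degree $d/2$ with distinct rational roots.
We choose all of them outside $D$, except that one of them is $0$ when $\nu =1$.
Then $g^2\in B(\Q )$.

\begin{prop} \label{prop:degen}
Let $f\in B(\Q [[\varepsilon ]])$ satisfy $f\equiv g^2 \pmod \varepsilon$, and assume that its generic point lies in $B^{\circ }$.
Then the representation of $G_{\Q ((\varepsilon ))}$ on $F_f$ takes values in $\Omega (F_f)$ and lifts to $\Spin (F_f)$.
If $n$ is even, then the discriminant of $F_f$ is a square.
\end{prop}
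\begin{proof}
The special fibre $C_0$ consists of the two lines $y=\pm g(x)$.
They meet in one node over each root $c$ of $g$, and the nodes and their branches are defined over $\Q$.
Away from the nodes the cover $q$ is \'etale, so $q^*\cG$ has no vanishing cycles there.
For a root $c\notin D$ we have $\Phi _c\simeq \cG _c(-1)$.

Suppose that $\nu =1$ and $c=0$.
Since the fibre of $X$ at $0$ is split, the Tate uniformization gives an exact sequence
\[
0\to k(1)\to \cG \to j_!k\to 0
\]
on the henselization of $\PP ^1$ at $0$.
The sheaf $q^*j_!k$ is the kernel of the map from $k$ to the constant sheaf on the section $x=y=0$, and the latter has no vanishing cycles.
Hence the vanishing cycles of $q^*\cG$ at this node lie in degree one, and $\Phi _0$ has the composition factors $k$ and $k(-1)$.
We also have $\cG _0=k(1)$.

Thus Eq.(\ref{eq:van}) holds in all cases, and for every root $c$ of $g$ we have
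\begin{equation}
\det \cG _c=\chi ,\qquad \dim \Phi _c=2,\qquad \det \Phi _c=\chi ^{-1}.
\label{eq:dets}
\end{equation}
The involution $y\mapsto -y$ exchanges the two lines, and $H^0(\PP ^1,\cG )=0$.
The normalization of $C_0$ therefore gives an exact sequence
\begin{equation}
0\to L\to H^1(C_0,q^*\cG )^-\to H^1(\PP ^1,\cG )\to 0,\qquad L=\bigoplus _c\cG _c .
\label{eq:norm}
\end{equation}
By Eq.(\ref{eq:van}) the middle term is a subspace of $F_f$.
The form of $F_f$ restricts on it to the sum of the cup products on the two lines.
In particular $L$ is orthogonal to the middle term, so $L$ is totally isotropic.
We have $\dim L=d-\nu$ and
\[
\det L=\chi ^{d/2}=(\chi ^{d/4})^2 .
\]
By Proposition \ref{prop:lift}, the first assertion will follow if the action on $L^{\perp }/L$ is trivial.

Let $\nu =0$.
The middle term of Eq.(\ref{eq:norm}) has dimension $r+d=n-\dim L$, so it equals $L^{\perp }$.
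Hence $L^{\perp }/L\simeq H^1(\PP ^1,\cG )$, with the form multiplied by a scalar, and the action is trivial by Proposition \ref{prop:seed}.
As a quadratic space, $F_f$ is the orthogonal sum of $L^{\perp }/L$ and $d$ hyperbolic planes.
Since $d$ is even, Proposition \ref{prop:seed} also gives the assertion on the discriminant.

Let $\nu =1$, so that $r=0$ and $n=2d-1$ is odd.
Then $L=H^1(C_0,q^*\cG )^-$, and $L^{\perp }/L$ is a line on which the Galois group acts by $\det F_f$.
By Eq.(\ref{eq:van}) the space $F_f/L$ embeds in $\bigoplus _c\Phi _c$, and both have dimension $d$.
Eq.(\ref{eq:dets}) now gives $\det F_f=\chi ^{d/2}\chi ^{-d/2}=1$.
\end{proof}

\section{Galois realization of spin groups} \label{sec:main}

We remove the reflections in Proposition \ref{prop:monod} by passing to a cover of $B$ that is still rational.
Set $N=d+1$ if $\mu \leq d+1$.
Otherwise $d=4$ and $\nu =0$ by Eq.(\ref{eq:mu}), and we set $N=8$.
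Choose a monic separable polynomial $\delta \in \Q [x]$ of degree $N$ which vanishes at every point with a multiplicative fibre.
For a polynomial $s$ of degree less than $N$, let $f_s$ be the remainder of $s^2$ modulo $\delta$.
We define the cone
\begin{equation}
\hat{Y}=\{ s\mid \deg f_s\leq d,\ \text{ and } s(0)=0 \text{ if } \nu =1\} ,
\end{equation}
and we denote by $Y\subset \PP ^{N-1}$ the corresponding projective variety over $\Q$.

Over $\overline{\Q }$ the values $s(t)$ at the roots of $\delta$ are coordinates, and $f_s(t)=s(t)^2$.
Hence $s\mapsto f_s$ defines finite surjective maps $\hat{Y}\to B$ and $Y\to \PP (B)$.
Geometrically, the first map is the quotient by the group of sign changes of the coordinates.

\begin{prop} \label{prop:Y}
The variety $Y$ is smooth, geometrically irreducible and rational over $\Q$.
The polynomial $g$ defines a rational point of $Y$, and $f_g=g^2$.
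\end{prop}
\begin{proof}
The last assertion holds because $\deg g^2=d<N$.
If $N=d+1$, then $Y$ is a projective space.

Let $d=4$ and $N=8$.
For a polynomial $h$, set $\lambda (h)=\sum _{\delta (t)=0}h(t)/\delta '(t)$.
This is the coefficient of $x^7$ in the remainder of $h$ modulo $\delta$.
Thus $Y$ is defined by the three quadrics
\begin{equation}
\lambda (x^is^2)=\sum _{\delta (t)=0}\frac{t^is(t)^2}{\delta '(t)}=0\qquad (i=0,1,2).
\label{eq:quad}
\end{equation}
At a point of $Y$ at least four of the coordinates $s(t)$ are non-zero, since $f_s\neq 0$ has at most four roots.
By the Vandermonde determinant the Jacobian matrix has rank three.
Hence $Y$ is a smooth complete intersection of dimension four, and it is geometrically irreducible.

Write $s=s_1+s_2$, where $\deg s_1\leq 2$ and $s_2$ is a combination of $x^3,\dots ,x^7$.
Since $\lambda (x^is_1^2)=0$, Eq.(\ref{eq:quad}) is an inhomogeneous linear system for the three coefficients of $s_1$, with the matrix $(2\lambda (x^{i+l}s_2))_{0\leq i,l\leq 2}$.
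For $s_2=x^5$ its entries are $0$ when $i+l<2$ and $2$ when $i+l=2$, so it is invertible.
The projection $s\mapsto s_2$ is therefore a birational map from $Y$ to $\PP ^4$.
\end{proof}

\begin{thm} \label{thm:main}
Let $n\geq 7$, and let $p$ be an odd prime.
Then $\Spin _n(\Fp )$ is the Galois group of a regular extension of $\Q (t)$.
\end{thm}
\begin{proof}
Set $K=\Q (Y)$.
Choose a section of the cone $\hat{Y}$ over a dense open set $Y^{\circ }\subset Y$ on which $f_s\in B^{\circ }$.
Pulling back Eq.(\ref{eq:rho}), we obtain
\[
\rho :G_K\to \pi _1(Y^{\circ })\to \Or (F).
\]
Another section changes $f_s$ by a square factor independent of $x$, and gives an isomorphic representation.
By Proposition \ref{prop:degen} we have $\Spin (F)\simeq \Spin _n(\Fp )$.

The geometric monodromy groups on $Y$ and on $\hat{Y}$ coincide, since the function field of $\hat{Y}$ is purely transcendental over $K$.
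The cover $\hat{Y}\to B$ is geometrically irreducible and abelian.
Hence this group contains the commutator subgroup of the geometric monodromy group on $B^{\circ }$.
As $\Omega (F)$ is perfect, Proposition \ref{prop:monod} (i) gives
\begin{equation}
\rho (G_{\overline{\Q }(Y)})\supset \Omega (F).
\label{eq:geom}
\end{equation}

Next we show that the inertia group of every prime divisor $Z$ of $Y$ has an image of odd order.
For this we may work over $\overline{\Q }$.
Choose the section so that it is regular and non-zero at the generic point of $Z$.
Since $Y\to \PP (B)$ is finite, the image of $Z$ in $\PP (B)$ is a divisor.
The set $B\setminus B^{\circ }$ is a cone, so the generic point of $Z$ is mapped either into $B^{\circ }$ or to a smooth point of $B\setminus B^{\circ }$.
In the first case $\rho$ is unramified along $Z$.
In the second case the image of the inertia group is generated by $T^e$, where $T$ is the monodromy around the component in question and $e$ is the order of its equation along $Z$.
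By Proposition \ref{prop:monod} (ii), either $T$ has odd order, or $T^2=1$ and the equation is $f_s(t)=s(t)^2$ for a root $t$ of $\delta$.
In the latter case $e$ is even, and our claim follows.

Since $Y$ is smooth at the rational point $g$, there is an arc $s\in \hat{Y}(\Q [[\varepsilon ]])$ with $s\equiv g \pmod \varepsilon$ whose generic point lies over $Y^{\circ }$.
It gives a point $y\in Y^{\circ }(\Q ((\varepsilon )))$.
By Proposition \ref{prop:degen}, the pull-back $y^*\rho$ takes values in $\Omega (F)$ and lifts to $\Spin (F)$.

The group $\Or (F)/\Omega (F)$ has order four.
The homomorphism from $\pi _1(Y^{\circ })$ to this group is thus unramified along every divisor, and by purity it factors through $\pi _1(Y)$.
A smooth projective rational variety is geometrically simply connected, so $\pi _1(Y)=G_{\Q }$.
The homomorphism is trivial on $G_{\Q ((\varepsilon ))}$, which surjects onto $G_{\Q }$.
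Therefore $\rho$ takes values in $\Omega (F)$.

Pull back the class of the extension $\Spin (F)\to \Omega (F)$ by $\rho$, and let $\beta$ be its image in $\Br (Y^{\circ })\subset \Br (K)$.
Since $H^2(G_K,\{ \pm 1\} )$ injects into $\Br (K)$, the representation of $G_K$ lifts to $\Spin (F)$ if and only if $\beta =0$.
Let $\Delta \supset I$ be the images of the decomposition group and the inertia group of a prime divisor of $Y$.
The order of $I$ is odd, so the inflation map
\[
H^2(\Delta /I,\{ \pm 1\} )\to H^2(\Delta ,\{ \pm 1\} )
\]
is bijective.
Thus the restriction of $\beta$ to the decomposition group comes from the residue field, and $\beta$ has residue zero along the divisor.
By purity $\beta \in \Br (Y)$, and $\Br (Y)=\Br (\Q )$ because $Y$ is smooth, projective and rational over $\Q$ (see \cite[Chapters 3 and 6]{CTS}).
We have $y^*\beta =0$, and the map $\Br (\Q )\to \Br (\Q ((\varepsilon )))$ is injective.
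Hence $\beta =0$.

We obtain a lift $\tilde{\rho }:G_K\to \Spin (F)$.
By Eq.(\ref{eq:geom}), the group $\tilde{\rho }(G_{\overline{\Q }(Y)})$ has index at most two in the perfect group $\Spin (F)$, so it is the whole group.
Since $Y$ is rational, $\tilde{\rho }$ defines a geometrically irreducible \'etale Galois cover, with group $\Spin (F)$, of an open subset of an affine space over $\Q$.
By Bertini's theorem its restriction to a general line is geometrically irreducible, and such a line can be chosen over $\Q$.
This proves the theorem.
\end{proof}

Regularity passes to quotients, and Hilbert's irreducibility theorem gives the following statement.

\begin{cor}
Let $p$ be an odd prime, and let $G$ be the group of $\Fp$-points of a split simply connected group of type $B_m$ $(m\geq 3)$ or $D_{2m}$ $(m\geq 2)$.
Then $G$ and each of its quotients is the Galois group of infinitely many linearly disjoint extensions of any number field.
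For the type $D_{2m+1}$ $(m\geq 2)$, the same holds for the split group if $p\equiv 1\pmod 4$ and for the non-split group if $p\equiv 3\pmod 4$.
\end{cor}

\section{Galois realization of spin groups for the case of $p$-adic coefficients} \label{sec:padic}

The lift constructed in section \ref{sec:main} also serves for all powers of $p$.

\begin{thm} \label{thm:padic}
Let $n\geq 7$, and let $p$ be an odd prime.
Then the profinite group $\Spin _n(\Z _p)$ is the Galois group of a regular extension of $\Q (t)$, and of an extension of $\Q$.
\end{thm}
\begin{proof}
Let $\hat{\cV }$ be the local system of $p$-adic Tate modules of the smooth fibres of $X$, and set $\hat{F}=H^1(\PP ^1,j_*(\hat{\cV }\otimes \cK _f))$ for $f\in B^{\circ }$.
For every local monodromy $A$ of $\hat{\cV }\otimes \cK _f$, the image of $A-1$ is a direct summand, by the list in section \ref{sec:RES}.
Hence $j_*$ commutes with reduction modulo $p$.
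Since $H^0$ and $H^2$ vanish modulo $p$, the $\Z _p$-module $\hat{F}$ is free and $\hat{F}/p\hat{F}=F$.
Its cup product is therefore unimodular.
Such a form is determined by its reduction, so $\Spin (\hat{F})\simeq \Spin _n(\Z _p)$.

The representation of $\pi _1(Y^{\circ })$ on $\hat{F}$ reduces to $\rho$, so it has determinant one.
The spin group is \'etale over the special orthogonal group, and Hensel's lemma gives
\[
\Spin (\hat{F})=\Spin (F)\times _{\SO (F)}\SO (\hat{F}).
\]
After shrinking $Y^{\circ }$, the lift $\tilde{\rho }$ thus determines a homomorphism $\pi _1(Y^{\circ })\to \Spin (\hat{F})$, whose geometric image surjects onto $\Spin (F)$.

Proposition \ref{prop:DR} holds over $\Z _p$.
On the line in the proof of Proposition \ref{prop:monod}, the monodromy $T$ around a root of $f_1$ outside $D$ satisfies $(T-1)^2=0$ and $T\not\equiv 1\pmod p$.
The cover $\hat{Y}\to B$ has exponent two, so the geometric monodromy group on $Y$ contains $T^2$, and hence $T^{2p}=1+2p(T-1)$.
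This is a non-trivial element of the kernel of $\SO (\hat{F}/p^2\hat{F})\to \SO (F)$.
The kernel is isomorphic to $\bigwedge ^2F$, which is an irreducible module over $\Omega (F)$ for odd $p$ and $n\geq 7$.
It follows that the geometric image surjects onto $\Spin (\hat{F}/p^2\hat{F})$.

Since $p$ is odd, the $p$-th power map induces isomorphisms between the successive quotients of the congruence subgroups of $\Spin (\hat{F})$.
A closed subgroup that surjects onto $\Spin (\hat{F}/p^2\hat{F})$ is therefore the whole group.
By Bertini's theorem we choose a line over $\Q$ on which the geometric image modulo $p^2$ is unchanged.
By Hilbert's theorem we then choose a rational point of this line at which the image modulo $p^2$ is unchanged.
These give the two extensions.
\end{proof}

\end{document}
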